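\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,margin=2.2cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

\title{Smooth compactly supported steady Euler flows\\
with prescribed local behaviour}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct compactly supported $C^\infty$ steady solutions of the planar
Euler equations which are not locally radial. In fact, every solution of
$\Delta\psi=F(\psi)$ near a compact set with connected complement is
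approximated on that set, in every $C^k$ norm, by stream functions of smooth
steady flows with compact support. At the edge of the support the vorticity
cannot be a Lipschitz function of the stream function, and we never linearize
there. Instead we solve a nonlinear outer problem by minimization, show that
its solution meets a dead core with infinite order of contact, and match it
with smooth inner problems. The matching is controlled by a point vortex
equilibrium with a stagnation point of high order. The same construction gives
smooth compactly supported steady flows in $\R^3$ which, unlike Gavrilov's, are
not localizable.
\end{abstract}

\section{Introduction}\label{sec1}

A steady ideal fluid can move in a bounded region and be at rest everywhere
else, and one would like to know how much this confinement restricts the
motion. We study the stationary Euler equations
\begin{equation}\label{euler}
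\begin{cases}
u\cdot\nabla u+\nabla p=0,\quad \dv u=0&\text{in }\R^N,\\
u\in C_c^\infty(\R^N;\R^N),\quad p\in C_c^\infty(\R^N),
\end{cases}
\end{equation}
where $N=2$ or $N=3$. In the plane, every radial $\psi\in C_c^\infty$ gives the
solution $u=\nabla^\perp\psi=(-\partial_2\psi,\partial_1\psi)$. Sums of
translates of such fields with disjoint supports are again solutions, called
\emph{locally radial}. They all satisfy
\begin{equation}\label{loc}
u\cdot\nabla|u|^2=0 .
\end{equation}
We look for solutions of a different kind.

Several rigidity theorems limit the search. A smooth steady flow induced by a
nonnegative compactly supported vorticity is radial \cite{GPSY}. So is a
compactly supported flow whose moving region is a regular annular domain
\cite{Ruiz}; see also \cite{HN}. At low regularity there is more freedom.
Bounded weak solutions are obtained by convex integration \cite{CS}.
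G\'omez-Serrano, Park and Shi \cite{GPS} found nonradial vortex patches with
compactly supported velocity, and further weak solutions come from an
overdetermined problem in annuli \cite{EFRS}.

The closest result to ours is due to Enciso, Fern\'andez and Ruiz \cite{EFR}.
For each finite $k$ they constructed compactly supported steady flows of class
$C^k$ which are not locally radial. Their flows bifurcate from radial ones and
vanish to finite order at the edge of the support. To our knowledge, it has
remained open whether every planar solution of \eqref{euler} is locally radial.
For $N=3$, the existence of a nonzero solution was discovered by Gavrilov
\cite{Gav} and revisited by Constantin, La and Vicol \cite{CLV}. These flows
are \emph{localizable}, that is, they satisfy \eqref{loc}, and this is what
allows them to be cut off. The compactly supported flows of \cite{DEP} are not
localizable, but they are discontinuous.

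The first difficulty lies at the edge of the support. If $\Delta\psi=g(\psi)$
there with $g$ Lipschitz, unique continuation forces $\psi$ to be constant.
Hence the linearized operator must have an unbounded potential. In \cite{EFR}
this potential grows like the inverse square of the distance to the edge, and
it is handled by sharp weighted estimates. Contact of infinite order leads to a
stronger singularity.

The second difficulty is to leave the neighbourhood of the radial flows. A
local solution need not extend to the plane, and its linearization may be
degenerate. Moreover, its streamlines carry vorticity out of the region where
it is given, and they have to close up somewhere.

Our result says that, up to an arbitrarily small error, compact support does
not restrict the local behaviour of a semilinear steady flow. Below,
$\|\cdot\|_{C^k(K)}$ is the maximum over $K$ of the derivatives of order at
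most $k$.

\begin{Thm}\label{thm1}
Let $K\subset\R^2$ be compact with connected complement, let
$F\in C^\infty(\R)$, and let $\psi_0$ be a smooth solution of
\begin{equation}\label{semi}
\Delta\psi_0=F(\psi_0)
\end{equation}
in a neighbourhood of $K$. For every $k\in\mathbb N$ and $\delta>0$,
problem \eqref{euler} with $N=2$ has a solution such that
\[
\|u-\nabla^\perp\psi_0\|_{C^k(K)}<\delta .
\]
\end{Thm}

\begin{Thm}\label{thm2}
Let $K,F,\psi_0,k,\delta$ be as above, let $w\in C^\infty(\R)$ and let
$\ell>0$. Then problem \eqref{euler} with $N=3$ has an axisymmetric solution
such that
\[
\bigl\|u-\bigl(\nabla^\perp\psi_0,w(\psi_0)\bigr)\bigr\|_{C^k(K\times[-\ell,\ell])}<\delta .
\]
\end{Thm}

\begin{Cor}\label{cor}
\emph{(i)} For $N=2$ and $N=3$, problem \eqref{euler} has solutions which do
not satisfy \eqref{loc}. In particular there are planar solutions which are not
locally radial.

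\emph{(ii)} Given finitely many smooth Jordan curves which bound disjoint closed
regions, there is a planar solution of \eqref{euler} with closed streamlines
arbitrarily $C^k$-close to these curves.
\end{Cor}

The stream function of any smooth steady planar flow satisfies an equation
\eqref{semi} near each point where the velocity is not zero. The theorems
require no symmetry, smallness, boundary condition or nondegeneracy of
$\psi_0$. They apply, for instance, to any bounded piece of the cellular flow
$\psi_0=\sin x_1\sin x_2$. Thus, in comparison with \cite{EFR}, we obtain both
$C^\infty$ regularity and flows far from any radial one. We give no bound on the
size of the support. The assumption on $\R^2\setminus K$ cannot be dropped; see
Remark~\ref{rem:hole}.

The proof has four steps. First, we screen a given vorticity of positive total
mass by a wide, weak layer of opposite vorticity. This layer solves a convex
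minimization problem with absorption $v|\log v|^4$. The absorption is strong
enough to create a dead core near infinity, and close enough to linear to make
the solution $C^\infty$. Second, we solve smooth inner problems near $\psi_0$
and near a radial vortex, modulo harmonic polynomials. Third, we place a tiny
copy of $\psi_0$ at a highly degenerate stagnation point of a system of
concentrated vortices. Small changes of the vortices then create the harmonic
field which this copy needs. Finally, one scalar equation remains. In the plane
it holds by the balance of momentum, and in space it fixes the amount of swirl.

The scheme comes from the work of Gao, Guo and Zhang \cite{GGZ} on critical
elliptic systems with sublinear coupling. They confine the nonsmooth term to an
outer problem, treat it by minimization and comparison, obtain a dead core, and
match with smooth inner problems. In their setting the nonsmooth term is
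imposed by the system. Here it is introduced on purpose, and we use Schauder's
theorem in place of their contractions. Other ingredients are also borrowed.
The criterion for compact support goes back to \cite{BBC}, and the outer
problem is a smooth version of partial balayage \cite{GS}. Desingularization of
point vortices is well developed \cite{SV,LWZ}, and nested polygons are
classical vortex equilibria \cite{Aref}. The use of Runge-type approximation to
put a local model into a global flow, possibly at a small scale, is due to
\cite{EP,EPT} in the linear setting of Beltrami fields.

Section~\ref{sec2} reformulates both theorems as one planar problem, and
Section~\ref{sec3} collects the tools. Sections~\ref{sec4} and~\ref{sec5} deal
with the outer and the inner problems, which are matched in Section~\ref{sec6}.
The proofs are completed in Section~\ref{sec7}. The appendix contains the
computation for the point vortices.

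\section{The rescaled problem}\label{sec2}

For $\kappa\ge0$ and $x\in\R^2$ put
\[
\varrho=1+\kappa x_1,\qquad
L_\kappa\psi=\varrho^{-1}\dv(\varrho^{-1}\nabla\psi)
=\varrho^{-2}\bigl(\Delta\psi-\kappa\varrho^{-1}\partial_1\psi\bigr).
\]
We look for $\psi,\sigma,\cB\in C_c^\infty(\{\varrho>0\})$ such that
\begin{equation}\label{GSh}
\nabla^\perp\psi\cdot\nabla\sigma=0,\qquad
(L_\kappa\psi)\nabla\psi=\nabla\cB+(1-\varrho^{-2})\,\sigma\nabla\sigma .
\end{equation}
If $\kappa=0$, then $u=\nabla^\perp\psi$ and $p=\cB-|u|^2/2$ solve
\eqref{euler} with $N=2$, because
$u\cdot\nabla u=\nabla|u|^2/2-\Delta\psi\,\nabla\psi$.

If $\kappa>0$, consider the axis $\{X\in\R^3:X_1=-1/\kappa,\ X_3=0\}$. Let
$x_1+1/\kappa$ be the distance from $X$ to the axis, and let $x_2=X_2$. Let
$\mathbf e_1,\mathbf e_2,\mathbf e_3$ be the radial, axial and azimuthal unit
vectors, which form the standard basis at $X=0$. The axisymmetric field
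\begin{equation}\label{u3}
u=\varrho^{-1}\bigl(-\partial_2\psi\,\mathbf e_1+\partial_1\psi\,\mathbf e_2
+\sigma\,\mathbf e_3\bigr)
\end{equation}
is smooth, compactly supported and divergence free. By the first equation of
\eqref{GSh}, $u\cdot\nabla u$ has no azimuthal component, and
\[
u\cdot\nabla u=\tfrac12\nabla|u|^2-(L_\kappa\psi)\nabla\psi
-\varrho^{-2}\sigma\nabla\sigma .
\]
So $u$ solves \eqref{euler} with $N=3$ and $p=\cB+\sigma^2/2-|u|^2/2$. This is
the usual Grad--Shafranov reduction.

We now normalize the data, taking $w=0$ in the case of Theorem~\ref{thm1}.
Identify $\R^2$ with $\mathbb C$. A set is called \emph{symmetric}, and a
function \emph{even}, if it is invariant under $x\mapsto\bar x$. We use the
standard fact that a finite disjoint union of planar compact sets with
connected complements has connected complement.

Fill in the holes of a small smooth neighbourhood of $K$. Since
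$\R^2\setminus K$ is connected, this gives a smoothly bounded open set
$U\supset K$ such that $\R^2\setminus\overline U$ is connected and \eqref{semi}
holds near $\overline U$. Translate $\overline U$ into the upper half-plane, add
the mirror images of $U$ and $\psi_0$, and dilate. Finally cut off $F$ and $w$
away from $\psi_0(\overline U)$. We may therefore assume that
\begin{equation}\label{norm}
\begin{gathered}
U\text{ is symmetric},\quad \overline U\subset B_1,\quad
\R^2\setminus\overline U\text{ is connected},\\
\psi_0\text{ is even},\qquad F,w\in C_c^\infty((-M,M))\text{ for some }M>0.
\end{gathered}
\end{equation}
Here $B_r(z)$ is an open disc and $B_r=B_r(0)$. The copy of $\psi_0$ will have
size $\eps$ and amplitude $t$.

\begin{Thm}\label{thm3}
Assume \eqref{norm}. There is $C>0$ such that, for every small $\eta>0$, there
are $\eps,t,\kappa_0\in(0,1)$ and $\nu\in(0,\eta)$ with the following property.
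For each $\kappa\in[0,\kappa_0]$, system \eqref{GSh} has a solution for which,
with a suitable constant $c$, the function $\phi(y)=(\psi(\eps y)-c)/t$
satisfies in $U$
\begin{gather}
|\phi-\psi_0|\le C\eta,\qquad \sigma(\eps y)=t\eps^{-1}w(\phi(y)),
\label{close}\\
L_{\kappa\eps}\phi=F(\phi)-\nu+
\bigl(1-(1+\kappa\eps y_1)^{-2}\bigr)w(\phi)w'(\phi).\label{phieq}
\end{gather}
\end{Thm}

\section{Preliminaries}\label{sec3}

\subsection{Notation and classical results}

For compactly supported $\omega$ let
$\cN\omega(x)=\frac1{2\pi}\int\log|x-y|\,\omega(y)\,dy$. The operator $\cN$ maps
$L^4(B_r)$ boundedly into $W^{2,4}(B_{r'})$, hence compactly into
$C^1(\overline{B_{r'}})$, for all $r,r'$. It scales according to
\begin{equation}\label{scale}
\cN\bigl(\eps^{-2}g(\cdot/\eps)\bigr)(\eps y)=\cN g(y)+\frac{\log\eps}{2\pi}\int g .
\end{equation}
We expand potentials, at the origin and at infinity, by means of
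\begin{equation}\label{log}
\log|x-y|=\log|y|-\sum_{l\ge1}\frac1l\re\frac{x^l}{y^l},\qquad|x|<|y| .
\end{equation}
Standard elliptic estimates and Schauder's fixed point theorem are used as in
\cite{GT}. We also need two classical theorems.

\begin{Lem}[Walsh \cite{Walsh}]\label{walsh}
Let $Q\subset\R^2$ be compact with connected complement. Every real function
which is continuous on $Q$ and harmonic in its interior is a uniform limit on
$Q$ of harmonic polynomials.
\end{Lem}

\begin{Lem}[Carleman \cite{Car}]\label{carleman}
If $\zeta\in W^{2,4}_{\rm loc}(\R^2)$ satisfies $|\Delta\zeta|\le C|\zeta|$ and
vanishes on a nonempty open set, then $\zeta=0$.
\end{Lem}

\subsection{A point vortex equilibrium}

Let $d\ge3$ be an integer and $n=2d+1$. For distinct
$z_1,\dots,z_{2n}\in\mathbb C\setminus\{0\}$ and real
$\gamma_1,\dots,\gamma_{2n}$ set
\[
V_j=\sum_{i\ne j}\frac{\gamma_i}{z_j-z_i},\qquad
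M_l=\sum_j\gamma_jz_j^{-l}.
\]
Thus $\overline{V_j}$ is the gradient of $\sum_{i\ne j}\gamma_i\log|x-z_i|$ at
$z_j$. By \eqref{log}, the term of degree $l\ge1$ in the Taylor series of
$\sum_j\gamma_j\log|x-z_j|$ at the origin is $-\re(M_lx^l)/l$.

Define $\mu\in(0,1)$ by $\mu+\mu^{-1}=2n/(n-1)$. The reference configuration
$(z^0,\gamma^0)$ consists of the roots of $z^n=1$, each with strength $1$, and
the roots of $z^n=-\mu^2$, each with strength $-\mu$. Its total strength is
\[
\Gamma=n(1-\mu)=\sqrt{n(1+\mu^2)}>1 .
\]
Define the index $j^*$ by $z^0_{j^*}=\overline{z^0_j}$. We only consider
configurations with $z_{j^*}=\overline{z_j}$ and $\gamma_{j^*}=\gamma_j$. With an
additional parameter $\beta\in\R$, the map
\[
\mathcal E(z,\gamma,\beta)=\bigl((V_j-\beta)_{j=1}^{2n},(M_l)_{l=1}^d\bigr)
\]
then takes values in the real vector space
$\mathcal Y=\{b\in\mathbb C^{2n}:b_{j^*}=\overline{b_j}\}\times\R^d$.

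\begin{Lem}\label{host}
One has $\mathcal E(z^0,\gamma^0,0)=0$, and the differential of $\mathcal E$ at
this point is onto $\mathcal Y$. Consequently there is a smooth map
$a\mapsto(z(a),\gamma(a),\beta(a))$, defined near $0\in\mathcal Y$ and equal to
$(z^0,\gamma^0,0)$ at $0$, such that $\mathcal E(z(a),\gamma(a),\beta(a))=a$.
\end{Lem}

The proof is given in Appendix~\ref{secA}.

\section{The outer problem}\label{sec4}

Fix an odd, continuous, nondecreasing function $f$, smooth on $(0,\infty)$, with
\[
f(s)=s|\log s|^4\quad\text{for }0<s\le e^{-10},\qquad f(s)=1\quad\text{for }s\ge1,
\]
and let $\widehat f(s)=\int_0^sf$. Given $R,\Lambda\ge1$, let
\[
\mathcal W=\Bigl\{\omega\in L^4(\R^2):\ |\omega|\le\Lambda\one_{B_R},\
\int\omega\ge1\Bigr\}.
\]
With the weak topology of $L^4$, this set is compact and metrizable. For
$\omega\in\mathcal W$ and small $\lambda>0$ we solve
\begin{equation}\label{outer}
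-L_\kappa v+\lambda^2f(v)=\omega .
\end{equation}
The stream function will be $\psi=-v$.

\subsection{The outer minimizer and its dead core}

The function $\widehat f^{-1/2}$ is integrable at $0$ and not at $\infty$. We
can therefore define $W$ by
\[
W(\tau)=0\quad(\tau\le0),\qquad
\int_0^{W(\tau)}\bigl(2\widehat f(s)\bigr)^{-1/2}ds=\tau\quad(\tau>0).
\]
Then $W\in C^2(\R)$, $W''=f(W)$, and $W,W'\to\infty$ as $\tau\to\infty$. Fix $A$
with $W(A)\ge1$ and $W'(A)\ge\Lambda R^2$, and put
$D_\lambda=B_{(2A+2)/\lambda}$. We always take $\kappa$ so small that
$\kappa|x|\le1/2$ on $D_\lambda$. In particular $1/2\le\varrho\le3/2$ there.

\begin{Lem}\label{dead}
For each $\lambda\in(0,1/R)$ there is $\kappa_1>0$ such that, for
$\kappa\in[0,\kappa_1]$ and $\omega\in\mathcal W$, equation \eqref{outer} has a
unique solution $v=S_\kappa(\omega)$ in $H_0^1(D_\lambda)$. It satisfies
\begin{equation}\label{deadcore}
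v=0\quad\text{for }|x|\ge(2A+1)/\lambda,\qquad
\lambda^2\int|v|\le C(R,\Lambda).
\end{equation}
It belongs to $W^{2,4}$, and it is even if $\omega$ is even. The map
$(\kappa,\omega)\mapsto S_\kappa(\omega)$ is continuous from the compact space
$[0,\kappa_1]\times\mathcal W$ to $C^1(\overline{D_\lambda})$.
\end{Lem}

\begin{proof}
The solutions are the critical points of
\[
v\longmapsto\int_{D_\lambda}\frac{|\nabla v|^2}{2\varrho}
+\varrho\bigl(\lambda^2\widehat f(v)-\omega v\bigr).
\]
This functional is $C^1$, coercive and strictly convex. Existence, uniqueness
and evenness follow.

Let $v_1\in H_0^1(B_{1/\lambda})$ solve $-\Delta v_1=\Lambda\one_{B_R}$, so that
$0\le v_1\le\frac12\Lambda R^2\log\frac1{\lambda|x|}$. Set
\[
v^+(x)=
\begin{cases}
W(A)+v_1(x),&|x|\le1/\lambda,\\
W\bigl(A+\frac12-\frac12\lambda|x|\bigr),&|x|\ge1/\lambda .
\end{cases}
\]
For $|x|<1/\lambda$ we have $f(v^+)=1$. Hence, if $\kappa_1$ is small in terms
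of $\lambda$,
\[
-L_\kappa v^++\lambda^2f(v^+)=\Lambda\one_{B_R}+O(\kappa)+\lambda^2\ge|\omega| .
\]
For $|x|>1/\lambda$ we use $\kappa/\varrho\le1/|x|$ and $W'\ge0$ to get
\[
L_\kappa v^+\le\varrho^{-2}\Bigl(\frac{\lambda^2}4f(v^+)
-\frac\lambda2\Bigl(\frac1{|x|}-\frac\kappa\varrho\Bigr)W'\Bigr)
\le\lambda^2f(v^+).
\]
Across $|x|=1/\lambda$ the radial derivative drops from $-\lambda\Lambda R^2/2$
to $-\lambda W'(A)/2$. So $v^+$ is a weak supersolution and $-v^+$ is a weak
subsolution. Since $f$ is nondecreasing, testing with $(\pm v-v^+)_+$ gives
$|v|\le v^+$. This proves \eqref{deadcore}.

For fixed $\lambda$ the functions $L_\kappa v$ are uniformly bounded, so the
solutions are bounded in $W^{2,4}(D_\lambda)$ and precompact in $C^1$. If the
data converge, every limit of the solutions solves the limit equation.
Continuity follows from uniqueness.
\end{proof}

We extend $v$ by zero to the plane.

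\subsection{Pointwise estimates}

Near the support of $\omega$, the outer layer only adds a large constant and a
small error to the potential.

\begin{Lem}\label{point}
Let $\delta_1>0$. If $\lambda$ is small enough, and then $\kappa_1$ is small
enough, every $v=S_\kappa(\omega)$ with $\kappa\in[0,\kappa_1]$ and
$\omega\in\mathcal W$ is nonnegative and satisfies
\begin{equation}\label{outest}
\min_{\overline{B_R}}v>1,\qquad
\max_{\overline{B_R}}|\nabla(v+\cN\omega)|<\delta_1,\qquad
\int|\nabla v|^2>\frac1{\delta_1}.
\end{equation}
\end{Lem}

\begin{proof}
First let $\kappa=0$, and put $m=\int\omega\ge1$. As $v$ has compact support,
$v=\cN(\lambda^2f(v)-\omega)$ and $\lambda^2\int f(v)=m$. The function
$g(y)=f(v(y/\lambda))$ satisfies $|g|\le\one_{B_{2A+2}}$, and \eqref{scale} gives
\[
v(x)+\cN\omega(x)=\frac m{2\pi}\log\frac1\lambda+\cN g(\lambda x).
\]
On $\overline{B_R}$ we therefore have $\nabla(v+\cN\omega)=O(\lambda)$ and
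$v=\frac m{2\pi}\log\frac1\lambda+O(1)$, with constants depending only on $R$
and $\Lambda$. By \eqref{deadcore},
\[
\int|\nabla v|^2=\int\omega v-\lambda^2\int f(v)v
=\frac{m^2}{2\pi}\log\frac1\lambda+O(1).
\]
This proves \eqref{outest} for $\kappa=0$ and small $\lambda$. The strict
inequalities persist for small $\kappa$, by the continuity in Lemma~\ref{dead}
and the compactness of $\mathcal W$. Finally, $\min\{v,0\}$ vanishes on $B_R$,
and testing \eqref{outer} with it gives $v\ge0$.
\end{proof}

\subsection{Smoothness across the edge of the dead core}

The next proof uses no information on the regularity of $\partial\{v>0\}$.

\begin{Lem}\label{smooth}
Each function $v$ in Lemma~\ref{point} is of class $C^\infty$ in
$\R^2\setminus\overline{B_R}$.
\end{Lem}

\begin{proof}
Outside $\overline{B_R}$ we have $L_\kappa v=\lambda^2f(v)$, so $v$ is smooth
where it is positive. Fix $k\ge1$ and put $\alpha=1/(2k)$. Let $x_0$ be a point
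where $h=v(x_0)$ is positive and small. Then
$B_{2h^\alpha}(x_0)\subset D_\lambda\setminus\overline{B_R}$. The function
$\widetilde v(y)=v(x_0+h^\alpha y)/h$ solves
\[
\Delta\widetilde v-h^\alpha\kappa\varrho^{-1}\partial_1\widetilde v
=\lambda^2\varrho^2f_h(\widetilde v)\quad\text{in }B_2,\qquad
f_h(s)=h^{2\alpha-1}f(hs),
\]
where $\varrho$ is evaluated at $x_0+h^\alpha y$. Since
$f(s)\le C_\alpha s^{1-\alpha}$ for all $s\ge0$, we have
$0\le f_h(s)\le C_\alpha(1+s)$. Thus $1+\widetilde v$ is a positive solution of
a linear equation with uniformly bounded coefficients, and it equals $2$ at the
origin. Harnack's inequality bounds $\widetilde v$ in $B_1$, and then
$\nabla\widetilde v$ is bounded in $B_{1/2}$. Hence $1/2\le\widetilde v\le2$ in a
disc whose radius does not depend on $x_0$.

On $[1/2,2]$ the functions $f_h(s)=h^{2\alpha}s(\log h+\log s)^4$ are bounded in
every $C^j$ norm, uniformly in $h$. Schauder estimates give
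$|D^k\widetilde v(0)|\le C_k$, that is,
\[
|D^kv(x_0)|\le C_k\,v(x_0)^{1/2}.
\]
So every derivative of $v$ on $\{v>0\}\setminus\overline{B_R}$ extends
continuously by zero to $\{v=0\}$. Let $g$ be one of these extensions and let
$v(x)=0$. If $v(x')>0$, integrate $\nabla g$ along the segment from $x'$ towards
$x$, up to the first zero of $v$. This gives $g(x')=o(|x'-x|)$. Hence $g$ is
differentiable at $x$ with zero gradient, and the lemma follows by induction.
\end{proof}

\section{The inner problem}\label{sec5}

\subsection{Solvability modulo harmonic polynomials}

Let $D$ be a smoothly bounded, bounded, symmetric open set. Let
$G\in C^\infty(\R)$, and let $\Phi\in C(\overline D)$ be even. We write
$\|\cdot\|$ for the supremum norm on $\overline D$ and put
\[
\mathcal A(\phi)=\phi-\cN\bigl(\one_DG(\phi)\bigr),\qquad
\mathcal V=\one_DG'(\Phi).
\]

\begin{Lem}\label{inner}
Let $Y$ be a linear space of harmonic polynomials, invariant under the
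reflection $y\mapsto\bar y$. Assume that $\zeta=0$ is the only function in
$W^{2,4}_{\rm loc}(\R^2)$ with
\begin{equation}\label{coker}
\zeta=\cN(\mathcal V\zeta),\qquad\int\mathcal V\zeta\,q=0\quad\text{for all }q\in Y.
\end{equation}
Then there are $\eta_0\in(0,1)$, $C>0$, a finite-dimensional space $Z\subset Y$,
and continuous maps $e\mapsto\phi[e]\in C(\overline D)$ and
$e\mapsto q[e]\in Z$, defined for $e\in C(\overline D)$ with $\|e\|\le\eta_0$,
such that
\[
\mathcal A(\phi[e])=\mathcal A(\Phi)+q[e]+e,\qquad
\|\phi[e]-\Phi\|+\|q[e]\|\le C\|e\| .
\]
Both maps commute with the reflection.
\end{Lem}

\begin{proof}
The map $\mathcal A$ is $C^1$ on $C(\overline D)$, and
$\mathcal A'(\Phi)\varphi=\varphi-\cN(\mathcal V\varphi)$ is a compact
perturbation of the identity. Suppose that a Radon measure $\mathfrak m$ on
$\overline D$ annihilates $Y$ and the range of $\mathcal A'(\Phi)$. Put
$\zeta=\cN\mathfrak m\in L^4_{\rm loc}$. Fubini's theorem gives
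$\mathfrak m=\mathcal V\zeta\,dy$. So $\zeta\in W^{2,4}_{\rm loc}$ satisfies
\eqref{coker}, and $\mathfrak m=0$.

The range of $\mathcal A'(\Phi)$ is closed and has finite codimension. Hence
there is a finite-dimensional $Z\subset Y$, which we may take reflection
invariant, such that $(\varphi,q)\mapsto\mathcal A'(\Phi)\varphi-q$ maps
$C(\overline D)\times Z$ onto $C(\overline D)$. This operator has
finite-dimensional kernel, so it has a bounded right inverse $(J_1,J_2)$. After
averaging, the right inverse commutes with the reflection. Now apply the
inverse function theorem at $0$ to
\[
g\longmapsto\mathcal A(\Phi+J_1g)-\mathcal A(\Phi)-J_2g,
\]
whose differential is the identity.
\end{proof}

\subsection{The prescribed flow}

The function $h_0=\psi_0-\cN(\one_UF(\psi_0))$ is even, continuous on
$\overline U$ and harmonic in $U$.

\begin{Prop}\label{core}
Lemma~\ref{inner} applies to $(D,G,\Phi)=(U,F,\psi_0)$, with $Y$ the space of all
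harmonic polynomials. The resulting maps $\phi^0,q^0$ satisfy
\begin{equation}\label{coreeq}
\phi^0[e]=\cN\bigl(\one_UF(\phi^0[e])\bigr)+h_0+q^0[e]+e\quad\text{on }\overline U .
\end{equation}
\end{Prop}

\begin{proof}
If $\zeta$ satisfies \eqref{coker}, then $\zeta=0$ near infinity by \eqref{log}.
Since $\Delta\zeta=\mathcal V\zeta$, Lemma~\ref{carleman} gives $\zeta=0$.
\end{proof}

\subsection{The concentrated vortices}

From now on $\Phi$ is a fixed smooth radial function with $\Phi'(r)>0$ for
$r>0$, such that $\Phi=\log r$ for $r\ge1$ and $\Phi-r^2$ is constant near $0$.
Define $G$ by $G(\Phi)=\Delta\Phi$ and by $G=4$ on $(-\infty,\Phi(0)]$. Then $G$
is smooth and vanishes on $[0,\infty)$. Moreover $\int G(\Phi)=2\pi$ and
$\Phi=\cN(G(\Phi))$.

\begin{Prop}\label{vortex}
Lemma~\ref{inner} applies to $(B_2,G,\Phi)$, with $Y$ the space of affine
functions. The resulting maps $\phi^1,q^1$ satisfy
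\begin{equation}\label{vorteq}
\phi^1[e]=\cN\bigl(\one_{B_2}G(\phi^1[e])\bigr)+q^1[e]+e\quad\text{on }\overline{B_2}.
\end{equation}
\end{Prop}

\begin{proof}
Let $\zeta$ satisfy \eqref{coker}. It is smooth, and $\zeta=O(r^{-2})$ at
infinity by \eqref{log}. Each real Fourier coefficient $\zeta_l(r)$ of order $l$
solves
\[
\zeta_l''+r^{-1}\zeta_l'-l^2r^{-2}\zeta_l=G'(\Phi)\zeta_l .
\]
For $l=0,1$ the decay forces $\zeta_l=0$ for $r>1$, hence for all $r>0$. Let
$l\ge2$. The positive function $\Phi'$ solves the equation with $l=1$, so
$g=\zeta_l/\Phi'$ satisfies
\[
\bigl(r\Phi'^2g'\bigr)'=(l^2-1)r^{-1}\Phi'^2g .
\]
Also $g=O(r)$ at $0$ and $g=O(1/r)$ at infinity. The maximum principle gives
$g=0$.
\end{proof}

\section{Matching the inner and outer solutions}\label{sec6}

\subsection{Choice of the parameters}

Let $0<\eta\le\eta_0$, with $\eta_0$ from Proposition~\ref{core}. We make the
following choices in order.

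\begin{enumerate}
\item Let $K'\subset B_2\setminus\overline U$ be a symmetric finite union of
disjoint closed squares. We take it so that $E=B_2\setminus(U\cup K')$ has
measure small enough for
\begin{equation}\label{smallE}
\max_{\overline{B_2}}|\cN g|\le\eta/4\qquad\text{whenever }|g|\le\|F\|_\infty\one_E .
\end{equation}

\item Let $C_0$ bound $|\cN g|+|q^0[e]|+1$ on $\overline{B_2}$ for all
$|g|\le\|F\|_\infty\one_{B_2}$ and $\|e\|\le\eta_0$. Apply Lemma~\ref{walsh} on
$\overline U\cup K'$ and take the even part. This gives an even harmonic
polynomial $P$ with
\begin{equation}\label{runge}
|P-h_0|\le\eta/4\quad\text{on }\overline U,\qquad P\ge M+C_0\quad\text{on }K' .
\end{equation}
The second inequality will switch off the vorticity $F(\phi)$ on $K'$.

\item Let $d\ge3$ bound the degrees of $P$ and of all the $q^0[e]$, and satisfy
$4\|F\|_\infty/(d-1)\le\eta/4$. We use Lemma~\ref{host} with this $d$.

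\item The function $\Psi(x)=\sum_j\gamma_j^0\log\bigl(|x-z_j^0|/|z_j^0|\bigr)$
vanishes at $0$, tends to $+\infty$ at infinity, and tends to $\pm\infty$ at each
vortex. Choose $\rho$ small and $R$ large so that the closed discs of radius
$\rho$ about $0,z_1^0,\dots,z_{2n}^0$ are disjoint and lie in $B_R$, and
\[
|\Psi|\ge4\ \text{ on }\partial\Omega,\qquad\Psi\ge4\ \text{ on }\partial B_R,
\qquad\text{where }\Omega=B_R\setminus\bigcup_j\overline{B_\rho(z_j^0)} .
\]

\item Let $\eps$ be small and put $t=\eps^{d+1/2}$.
\end{enumerate}

The constants in $O(\cdot)$ below may depend on the first four choices, but not
on $\eps$. The value of $t$ serves two purposes. The coefficients of
$tP(x/\eps)$ are $O(\eps^{1/2})$, so a small change of the vortices can produce
them. On the other hand, the Taylor terms of degree greater than $d$, which we
do not control, are $o(t)$ on $B_{2\eps}$.

\subsection{The matching map}

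Let $\mathcal X$ be the set of all
\[
\mathbf x=(a,e_0,e_1,\dots,e_{2n},\theta)\in
\mathcal Y\times C(\overline U)\times C(\overline{B_2})^{2n}\times C(\overline\Omega)
\]
such that $e_0$ and $\theta$ are even, $e_{j^*}(y)=e_j(\bar y)$ for $j\ge1$, and
\[
|a|\le\eps^{1/4},\qquad\|e_0\|\le\eta,\qquad\|e_j\|\le\eps^{3/2}\quad(j\ge1).
\]
It is closed and convex. Given $\mathbf x\in\mathcal X$, write $z,\gamma,\beta$
for $z(a),\gamma(a),\beta(a)$, and define
\[
\widehat\omega(y)=
\begin{cases}
F(\phi^0[e_0](y)),&y\in U,\\
F(\theta(\eps y)/t),&y\in\eps^{-1}\Omega\setminus(U\cup K'),\\
0,&\text{otherwise}.
\end{cases}
\]
The inner vorticity is the even function $\omega=\omega_0+\sum_{j\ge1}\omega_j$,
where
\[
\omega_0(\eps y)=t\eps^{-2}\widehat\omega(y),\qquad
\omega_j(z_j+\eps y)=\gamma_j\eps^{-2}\one_{B_2}(y)\,G(\phi^1[e_j](y)).
\]
Each term depends continuously on $\mathbf x$ in $L^4$. We have
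$\omega_0=O(\eps^{3/2})$. For $j\ge1$ we have $\int|\omega_j|=O(1)$ and
$\int\omega_j=2\pi\gamma_j+O(\eps^{3/2})$, and therefore
\begin{equation}\label{far}
\cN\omega_j=\gamma_j\log|x-z_j|+O(\eps)\quad\text{on }
\overline{B_R}\setminus B_\rho(z_j^0).
\end{equation}

We call an even function $\psi\in C^1(\overline{B_R})$ \emph{admissible} for
$\mathbf x$ if
\begin{equation}\label{adm}
|\nabla(\psi-\cN\omega)|\le\eps^{d+1}\quad\text{on }\overline{B_R}.
\end{equation}
From such a function we read off new inner data. For even
$g\in C(\overline{B_2})$, let $g_l$ be the coefficients of its cosine series on
the unit circle, and let $\Pi g=\sum_{l=0}^dg_l\re y^l$. If $g$ is harmonic,
$\Pi g$ is its Taylor polynomial of degree $d$. Put
\begin{gather*}
H(y)=t^{-1}\psi(\eps y)-\cN(\one_{B_2}\widehat\omega)(y),\qquad
Q=P+q^0[e_0]=\Pi Q,\\
h_j=\psi-\cN\omega_j,\qquad
b_j=\nabla h_j(z_j)-\gamma_j\eps^{-1}\nabla q^1[e_j]\in\mathbb C\qquad(j\ge1).
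\end{gather*}
Define $T(\mathbf x,\psi)=(a',e_0',\dots,e_{2n}',\theta')$ by
\begin{align*}
a'&=a-\Bigl(\bigl(\overline{b_j}-\beta\bigr)_{j=1}^{2n},\
\bigl(l\,t\eps^{-l}(Q_l-H_l)\bigr)_{l=1}^d\Bigr),\\
e_0'&=(H-\Pi H)+(P-h_0)+\cN(\one_E\widehat\omega),\\
e_j'(y)&=\gamma_j^{-1}\bigl(h_j(z_j+\eps y)-h_j(z_j)-\eps\nabla h_j(z_j)\cdot y\bigr),\\
\theta'&=\psi-t(H_0-Q_0).
\end{align*}
The map $T$ is continuous in $(\mathbf x,\psi)$, with the $C^1$ norm on $\psi$.

\begin{Lem}\label{self}
Let $\eps$ be small. If $\mathbf x\in\mathcal X$ and $\psi$ is admissible for
$\mathbf x$, then $|H-\Pi H|\le\eta/2$ on $\overline{B_2}$ and
$T(\mathbf x,\psi)\in\mathcal X$.
\end{Lem}

\begin{proof}
The symmetry conditions are preserved, because all the maps involved commute
with the reflection. By \eqref{scale} and \eqref{adm}, on $\overline{B_2}$ we have
\[
H=\text{const}+H^{(1)}+H^{(2)}+O(\eps^{3/2}),
\]
where
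\[
H^{(1)}=\cN(\one_{\R^2\setminus B_2}\widehat\omega),\qquad
H^{(2)}(y)=t^{-1}\sum_{j\ge1}\cN\omega_j(\eps y).
\]

Formula \eqref{log} gives
$H^{(1)}_l=-\frac1{2\pi l}\int_{|y|>2}\widehat\omega\,y^{-l}\,dy$ for $l\ge1$.
Hence
\[
H^{(1)}_l=O(\eps^{-1})\quad(l=1,2),\qquad
|H^{(1)}_l|\le\frac{2^{2-l}\|F\|_\infty}{l(l-2)}\quad(l\ge3).
\]
Summing over $l>d$, we get
$|H^{(1)}-\Pi H^{(1)}|\le4\|F\|_\infty/(d-1)\le\eta/4$ on $\overline{B_2}$. As
$d\ge3$, we also get $t\eps^{-l}H^{(1)}_l=O(\eps^{1/2})$ for $1\le l\le d$.

The function $\sum_{j\ge1}\cN\omega_j$ is harmonic in $B_\rho$, where it obeys
\eqref{far}. Thus
\[
H^{(2)}-\Pi H^{(2)}=O(\eps^{d+1}/t)=O(\eps^{1/2}),\qquad
t\eps^{-l}H^{(2)}_l=-M_l/l+O(\eps)\quad(1\le l\le d).
\]
It follows that $|H-\Pi H|\le\eta/2$ for small $\eps$. Together with
\eqref{smallE} and \eqref{runge}, this gives $\|e_0'\|\le\eta$. Since
$Q_l=O(1)$, it also follows that
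\begin{equation}\label{jet}
l\,t\eps^{-l}(Q_l-H_l)=M_l+O(\eps^{1/2}),\qquad1\le l\le d .
\end{equation}

Now let $j\ge1$. In $B_\rho(z_j^0)$, the function $\cN(\omega-\omega_j)$ is
harmonic and equals $\sum_{i\ne j}\gamma_i\log|x-z_i|+O(\eps)$. Its gradient
differs from $\nabla h_j$ by at most $\eps^{d+1}$. Hence $\|e_j'\|=O(\eps^2)$.
Using $\nabla q^1[e_j]=O(\eps^{3/2})$, we also obtain
$\overline{b_j}=V_j+O(\eps^{1/2})$. With \eqref{jet}, this shows that
\[
a'=a-\mathcal E(z,\gamma,\beta)+O(\eps^{1/2})=O(\eps^{1/2}).
\]
So all the bounds defining $\mathcal X$ hold for small $\eps$.
\end{proof}

\begin{Lem}\label{match}
Let $\eps$ be small, let $\psi$ be admissible for $\mathbf x\in\mathcal X$, and
suppose that $T(\mathbf x,\psi)=\mathbf x$. Then the following hold.
\begin{enumerate}
\item[\rm(i)] The function $\psi-\theta$ is constant, and
$\theta(\eps y)=t\,\phi^0[e_0](y)$ on $\overline U$.
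\item[\rm(ii)] One has $\omega_0=t\eps^{-2}\one_\Omega F(\theta/t)$, and
$\theta=\Psi+O(\eps^{1/4})$ on $\overline\Omega$. In particular $|\theta|>3$ near
$\partial\Omega$ and $\theta>3$ near $\partial B_R$.
\item[\rm(iii)] For $j\ge1$ there are constants $c_j$ such that
\[
\gamma_j\,\phi^1[e_j]\bigl((x-z_j)/\eps\bigr)=\psi(x)-\beta x_1-c_j
\quad\text{in }B_{2\eps}(z_j).
\]
Moreover $\phi^1[e_j]>0$ near $\partial B_2$, so that $\omega_j=0$ near
$\partial B_{2\eps}(z_j)$.
\end{enumerate}
\end{Lem}

\begin{proof}
The equation $a'=a$ says that $b_j=\beta$ for all $j\ge1$ and that $H_l=Q_l$ for
$1\le l\le d$. Since $\theta=\theta'$, we obtain on $\overline{B_2}$
\begin{equation}\label{rep}
t^{-1}\theta(\eps y)=\cN(\one_{B_2}\widehat\omega)+(H-\Pi H)+P+q^0[e_0].
\end{equation}
On $\overline U$ the right-hand side equals
$\cN(\one_UF(\phi^0[e_0]))+h_0+q^0[e_0]+e_0'$. By \eqref{coreeq} and
$e_0'=e_0$, this is $\phi^0[e_0]$, which proves (i).

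On $K'$ the right-hand side of \eqref{rep} is at least $P-C_0\ge M$, so $F$
vanishes at that value. Thus $\widehat\omega(y)=F(\theta(\eps y)/t)$ on all of
$\eps^{-1}\Omega$. Next, \eqref{rep} gives $\theta(0)=O(t)$, and
\eqref{far} and \eqref{adm} give $\psi-\psi(0)=\Psi+O(\eps^{1/4})$ on
$\overline\Omega$. This proves (ii).

Finally, \eqref{scale}, \eqref{vorteq} and $e_j'=e_j$ yield
\[
\psi(z_j+\eps y)=\cN\omega_j(z_j+\eps y)+h_j(z_j+\eps y)
=\gamma_j\phi^1[e_j](y)+\eps\,b_j\cdot y+\text{const}.
\]
Here $b_j\cdot y=\beta y_1$, and $\phi^1[e_j]=\log2+O(\eps^{3/2})$ on
$\partial B_2$. This proves (iii).
\end{proof}

\section{Finite-dimensional reduction}\label{sec7}

Fix $\chi\in C_c^\infty((1,2))$ with $\chi(3/2)=1$. We now fix $\eps$ so small
that Lemmas~\ref{self} and~\ref{match} hold and that, on $\mathcal X$,
\[
tM<1,\qquad t\|\phi^0[e_0]\|<1,\qquad\int\omega\ge2,\qquad
\sum_{j\ge1}\int\omega_j\ge2 .
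\]
This is possible because the last two quantities tend to $2\pi\Gamma$. The
function $\Psi$ takes the value $3/2$ in the connected set $\Omega$. So we may
also assume that, for some $c_0>0$, every $\theta$ in Lemma~\ref{match} satisfies
\begin{equation}\label{chi}
\int_\Omega\chi(\theta)^2\ge c_0 .
\end{equation}

We use Section~\ref{sec4} with $\Lambda=1+\sup_{\mathcal X}\|\omega\|_\infty$.
Three parameters remain: $\lambda$, a bound $s_*$ for the swirl, and $\kappa$.
They are chosen in this order. For $(\mathbf x,s)\in\mathcal X\times[0,s_*]$ set
\begin{equation}\label{defs}
\begin{gathered}
\Sigma_s(\tau)=t\eps^{-1}w(\tau/t)+s\chi(\tau),\qquad
\sigma=\one_\Omega\Sigma_s(\theta),\\
\widetilde\omega=\omega+(1-\varrho^{-2})\one_\Omega\,\Sigma_s(\theta)\Sigma_s'(\theta),
\qquad v=S_\kappa(\widetilde\omega),\qquad\psi=-v .
\end{gathered}
\end{equation}

\begin{Lem}\label{fixed}
Let $\lambda$ be small, let $s_*>0$, and let $\kappa\ge0$ be small in terms of
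$\lambda$ and $s_*$. Then there is $(\mathbf x,s)\in\mathcal X\times[0,s_*]$ such
that $\psi$ is admissible for $\mathbf x$, $T(\mathbf x,\psi)=\mathbf x$, and
\begin{equation}\label{clamp}
s=0\ \text{ if }\beta>0,\qquad s=s_*\ \text{ if }\beta<0 .
\end{equation}
\end{Lem}

\begin{proof}
Apply Lemma~\ref{point} with $\delta_1=\eps^{d+1}/2$. We have
$\widetilde\omega-\omega=O(\kappa)$ uniformly on $\mathcal X\times[0,s_*]$. So for
small $\kappa$, $\widetilde\omega$ belongs to $\mathcal W$ and $\psi$ is
admissible. By Lemmas~\ref{dead} and~\ref{self},
\[
(\mathbf x,s)\longmapsto\bigl(T(\mathbf x,\psi),\ \min\{s_*,(s-\beta)_+\}\bigr)
\]
is a continuous map of $\mathcal X\times[0,s_*]$ into itself. The functions
$\psi$ are bounded in $C^1$, and the vorticities are bounded in $L^\infty$. Hence
the functions $e_0',\dots,e_{2n}',\theta'$ are uniformly bounded and
equicontinuous, and the map has precompact range. Schauder's theorem gives a
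fixed point, and its last component satisfies \eqref{clamp}.
\end{proof}

By Lemma~\ref{match}, the only obstacle to a steady flow is now the number
$\beta$. We compute it from the balance of momentum.

\begin{Lem}\label{balance}
For the point given by Lemma~\ref{fixed} there is $\cB\in C_c^1(D_\lambda)$ such
that
\begin{equation}\label{almost}
(L_\kappa\psi)\nabla\psi=\nabla\cB+(1-\varrho^{-2})\sigma\nabla\sigma
+\beta\sum_{j\ge1}\omega_j\nabla x_1 .
\end{equation}
Moreover $\int|\cB|\le C_\eps$, with $C_\eps$ independent of $\lambda,s_*,\kappa$,
and
\begin{equation}\label{bal}
\beta\sum_{j\ge1}\int\varrho\,\omega_j=\kappa I,\qquad
I=\int\Bigl(\cB-\frac{|\nabla\psi|^2}{2\varrho^2}
+\frac{1+\varrho^{-2}}2\,\sigma^2\Bigr).
\end{equation}
\end{Lem}

\begin{proof}
On $\Omega$ put $\cB_0=t^2\eps^{-2}\int_M^{\theta/t}F$. By
Lemma~\ref{match}(ii), this function is constant near each component of
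$\partial\Omega$ and zero near $\partial B_R$. Extend it by these constants. Then
$\nabla\cB_0=\omega_0\nabla\psi$. For the same reason $\sigma$ vanishes near
$\partial\Omega$, so it is $C^1$. For $j\ge1$ put
\[
\cB_j(z_j+\eps y)=\gamma_j^2\eps^{-2}\one_{B_2}(y)\int_0^{\phi^1[e_j](y)}G .
\]
By Lemma~\ref{match}(iii), $\cB_j$ is $C^1$ and
$\nabla\cB_j=\omega_j(\nabla\psi-\beta\nabla x_1)$. Let
\[
\cB=\lambda^2\widehat f(v)+\sum_{j\ge0}\cB_j .
\]
Since $L_\kappa\psi=\widetilde\omega-\lambda^2f(v)$, we obtain \eqref{almost}. The
bound on $\cB$ follows from $0\le\widehat f(v)\le|v|$ and \eqref{deadcore}.

Multiply the first component of \eqref{almost} by $\varrho$ and integrate by
parts. The left-hand side becomes
\[
\int\dv(\varrho^{-1}\nabla\psi)\,\partial_1\psi
=-\frac\kappa2\int\varrho^{-2}|\nabla\psi|^2 .
\]
The first two terms on the right become $-\kappa\int\cB$ and
$-\frac\kappa2\int(1+\varrho^{-2})\sigma^2$. This is \eqref{bal}.
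\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm3}}]
If $s=0$, then $\int\sigma^2$ is bounded independently of $\lambda$. By the last
inequality in \eqref{outest}, we can fix $\lambda$ so small that $I<0$ whenever
$s=0$. We also require $\nu:=\lambda^2\eps^2/t<\eta$. For this $\lambda$,
Lemma~\ref{dead} bounds $\int|\nabla\psi|^2$ independently of $s_*$ and $\kappa$.
The two terms of $\Sigma_s$ have disjoint supports, so \eqref{chi} gives
$\int\sigma^2\ge c_0s^2$. We can therefore fix $s_*$ so large that $I>0$ whenever
$s=s_*$. Finally take $\kappa_0$ so small that Lemma~\ref{fixed} applies and
$\sum_{j\ge1}\int\varrho\,\omega_j>0$ for all $\kappa\le\kappa_0$.

Consider the point given by Lemma~\ref{fixed}. If $\kappa=0$, then \eqref{bal}
gives $\beta=0$. If $\kappa>0$, then $\beta$ has the sign of $I$. By
\eqref{clamp}, $\beta>0$ would imply $I<0$, and $\beta<0$ would imply $I>0$. So
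$\beta=0$ in both cases.

By Lemma~\ref{match} and $v>1$ on $\overline{B_R}$, each point of
$\overline{B_R}$ now has a neighbourhood in which
\[
L_\kappa\psi=g_1(\psi)+(1-\varrho^{-2})g_2(\psi)
\]
for some smooth functions $g_1,g_2$. Hence $\psi$ is smooth near
$\overline{B_R}$. By Lemmas~\ref{dead} and~\ref{smooth},
$\psi\in C_c^\infty(D_\lambda)$. The function $\sigma$ is locally a smooth function
of $\psi$, so it is smooth and $\nabla^\perp\psi\cdot\nabla\sigma=0$. Equation
\eqref{almost} with $\beta=0$ shows that $\cB$ is smooth and that \eqref{GSh}
holds.

Let $c=\psi-\theta$. Then $\phi=\phi^0[e_0]$ on $U$, and $\chi(\theta)=0$ on
$\eps U$. Proposition~\ref{core} and \eqref{defs} give \eqref{close}, with $C$
independent of $\eta$. Rescaling $L_\kappa\psi=\widetilde\omega-\lambda^2$ gives
\eqref{phieq}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorems~\ref{thm1} and~\ref{thm2}}]
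Apply Theorem~\ref{thm3} along a sequence $\eta\to0$. Take $\kappa=0$ for
Theorem~\ref{thm1}, and $\kappa=\min\{\kappa_0,\eta\}$ for Theorem~\ref{thm2}. By
\eqref{close}, \eqref{phieq} and interior estimates, the functions $\phi$ are
bounded in $C^j_{\rm loc}(U)$ for every $j$. Hence $\phi\to\psi_0$ in
$C^\infty_{\rm loc}(U)$.

Let $u$ be the solution of \eqref{euler} associated with $(\psi,\sigma,\cB)$ in
Section~\ref{sec2}. Then $\eps t^{-1}u(\eps\,\cdot)$ is also a solution. In the
plane it equals $\nabla^\perp\phi$ on $U$, which proves Theorem~\ref{thm1}. In
space it is given near $K\times[-\ell,\ell]$ by \eqref{u3}, with
$(\phi,w(\phi),\kappa\eps)$ in place of $(\psi,\sigma,\kappa)$. As
$\kappa\eps\to0$, the coordinates $(x_1,x_2)$ tend to $(X_1,X_2)$, the frame tends
to the standard basis, and $\varrho\to1$, all in $C^\infty_{\rm loc}(\R^3)$. This
proves Theorem~\ref{thm2}.
\end{proof}

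\begin{proof}[\textbf{Proof of Corollary~\ref{cor}}]
For (i) take $K=\overline{B_1}$, $\psi_0=x_1x_2$, $F=w=0$ and $k=1$. The model
field $u_0=(-x_1,x_2)$ has $u_0\cdot\nabla|u_0|^2=2(x_2^2-x_1^2)\not\equiv0$, so
\eqref{loc} fails when $\delta$ is small.

For (ii), a small perturbation makes the curves real analytic. Let $K$ be the
union of the closed regions which they bound, and solve $\Delta\psi_0=1$ in the
interior of $K$ with $\psi_0=0$ on $\partial K$. By analytic boundary regularity,
$\psi_0$ extends as a solution to a neighbourhood of $K$. By Hopf's lemma,
$\nabla\psi_0\ne0$ on $\partial K$. The functions $\phi$ of the previous proof
converge smoothly to $\psi_0$ near $K$. Their zero sets therefore contain regular
closed curves which converge smoothly to the components of $\partial K$.
\end{proof}

\begin{Rem}\label{rem:hole}\normalfont
Theorem~\ref{thm1} fails for $K=\{1/2\le|x|\le2\}$ and $\psi_0=x_1+\log|x|$. Every
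smooth steady flow in the plane satisfies
$\int_{\partial B_1}\bigl((u\cdot x)u+px\bigr)=0$. This identity survives
convergence in $C^1(K)$, because $u$ determines $p$ on $K$ up to a constant. For
$u=\nabla^\perp\psi_0$ and $p=-|u|^2/2$, however, the integral equals
$(-2\pi,0)$.
\end{Rem}

\appendix
\section{Basic identities for the two vortex rings}\label{secA}

Let $0\le m\le n-1$. For $\vartheta\ne0,1$ and $\mathfrak p=1/(1-\vartheta)$ we have
\begin{equation}\label{sum1}
\sum_{q^n=\vartheta}\frac{q^{-m}}{1-q}=n\mathfrak p,\qquad
\sum_{q^n=\vartheta}\frac{q^{1-m}}{(1-q)^2}
=n\mathfrak p\bigl(m-n(1-\mathfrak p)\bigr).
\end{equation}
For $|\vartheta|<1$ this follows by expanding in powers of $q$, and both sides
are rational in $\vartheta$. We also have
\begin{equation}\label{sum2}
\sum_{q^n=1,\,q\ne1}\frac{q^{-m}}{1-q}=\frac{n-1}2-m,\qquad
\sum_{q^n=1,\,q\ne1}\frac{q(q^{-m}-1)}{(1-q)^2}=\frac{m(n-m)}2 .
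\end{equation}
For $m=0$ the first formula follows by pairing $q$ with $1/q$, and the second is
trivial. When $m\le n-2$ is increased by one, the first sum decreases by $1$, and
the second increases by the first.

\begin{proof}[\textbf{Proof of Lemma~\ref{host}}]
We omit the superscript $0$. Label the rings $z^n=1$ and $z^n=-\mu^2$ by $+$ and
$-$, so that $\gamma_+=1$ and $\gamma_-=-\mu$. Put
\[
\mathfrak p_+=\frac1{1+\mu^2}=\frac{n-1}{2n\mu},\qquad
\mathfrak p_-=1-\mathfrak p_+=\frac{(n-1)\mu}{2n}.
\]
If $z_j$ lies on the ring $\pm$ and $z_i$ runs through the other ring, the
quotients $q=z_i/z_j$ are those in \eqref{sum1} with
$\mathfrak p=\mathfrak p_\pm$. Hence
\begin{equation}\label{equil}
z_jV_j=\sum_{i\ne j}\frac{\gamma_i}{1-z_i/z_j}
=\gamma_\pm\frac{n-1}2+\gamma_\mp n\mathfrak p_\pm=0 .
\end{equation}
Also $M_l=0$ for $1\le l<n$. So $\mathcal E$ vanishes at the reference point.

Write the variations as $\dot z_j=z_j\xi_j$ and $\dot\gamma_j=\gamma_j\tau_j$.
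With $q=z_i/z_j$,
\[
z_j\dot V_j=\sum_{i\ne j}\gamma_i
\Bigl(\frac{\tau_i}{1-q}+\frac{q(\xi_i-\xi_j)}{(1-q)^2}\Bigr),\qquad
\dot M_l=\sum_j\gamma_j(\tau_j-l\xi_j)z_j^{-l}.
\]
These formulas are complex linear in $(\xi,\tau)$. We say that a family
$(\xi_j)$ has \emph{mode} $m$ if $\xi_j=\xi_\pm z_j^{-m}$ on the ring $\pm$, with
$\xi_\pm\in\R$. Every family with $\xi_{j^*}=\overline{\xi_j}$ is uniquely a sum
of families of modes $0,\dots,n-1$. For $m\ge1$, the conjugate of a family of
mode $m$ has mode $n-m$.

Let $\xi$ and $\tau$ have mode $m$. By \eqref{sum1}--\eqref{equil},
$z_j\dot V_j=\frac12\gamma_\pm E_\pm z_j^{-m}$ on the ring $\pm$, where
\[
E_\pm=(n-1-2m)\tau_\pm+m(n-m)\xi_\pm
-(n-1)\bigl[\tau_\mp+m\xi_\mp+n\mathfrak p_\mp(\xi_\pm-\xi_\mp)\bigr].
\]
In particular,
\begin{gather}
E_+-E_-=(n-1-m)\bigl[2(\tau_+-\tau_-)-(n-m)(\xi_+-\xi_-)\bigr],\label{diff}\\
E_+=E_-=-m\bigl[2\tau_++(m-1)\xi_+\bigr]
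\quad\text{if }\xi_+=\xi_-\text{ and }\tau_+=\tau_- .\label{diag}
\end{gather}
Moreover $\dot M_l=0$ unless $l=n-m$, and in that case
\begin{equation}\label{mom}
\dot M_l=n\bigl[(\tau_+-l\xi_+)+\mu^{-1}(\tau_--l\xi_-)\bigr].
\end{equation}

Accordingly $\mathcal Y=\bigoplus_{m=0}^{n-1}\mathcal Y_m$, where $\mathcal Y_m$
has coordinates $(E_+,E_-)$ for $m\le d$ and $(E_+,E_-,\dot M_{n-m})$ for $m>d$.
The strengths must stay real. So whenever we use a family $\tau$ of mode
$m\ge1$, we must add its conjugate, and this contributes an element of
$\mathcal Y_{n-m}$. We show, in a suitable order, that each $\mathcal Y_m$ lies in
the range of the differential.

\emph{Case $m=0$.} Here $\tau$ is real, and
$E_\pm=\pm(n-1)\bigl[(\tau_+-\tau_-)-n\mathfrak p_\mp(\xi_+-\xi_-)\bigr]$. These
two linear forms are independent because $\mathfrak p_+\ne\mathfrak p_-$.

\emph{Case $2\le m\le d$.} For every $m$ with $2\le m\le n-2$, \eqref{diff} and
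\eqref{diag} show that $(\xi_+,\xi_-)\mapsto(E_+,E_-)$ is onto when $\tau=0$. For
$m\le d$ nothing more is needed.

\emph{Case $m=n-l$ with $2\le l\le d$.} By the previous case it suffices to
produce a vector with $E_\pm=0$ and $\dot M_l\ne0$. Take $\xi_\pm=2$ and
$\tau_\pm=1-m$. Then $E_\pm=0$ and $\dot M_l=n(1+\mu^{-1})(1-m-2l)\ne0$. The
conjugate of $\tau$ contributes to $\mathcal Y_l$, which is already in the range.

\emph{Case $m=n-1$.} With $\tau=0$ we get
\[
E_+=E_-=(n-1)\bigl[(1-n\mathfrak p_-)\xi_++(1-n\mathfrak p_+)\xi_-\bigr],\qquad
\dot M_1=-n(\xi_++\mu^{-1}\xi_-).
\]
These two linear forms are independent, since
\[
\mu^{-1}(1-n\mathfrak p_-)-(1-n\mathfrak p_+)=\frac{n+1}2\,(\mu^{-1}-1)\ne0 .
\]
The variation $\dot\beta=1$ gives the vector $(-2,-2\mu,0)\in\mathcal Y_{n-1}$.
It has $E_+\ne E_-$, so it supplies the third direction.

\emph{Case $m=1$.} The choice $\xi=0$, $\tau_\pm=1$ gives $E_\pm=-2$, up to an
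element of $\mathcal Y_{n-1}$. By \eqref{diff}, the choice $\tau=0$,
$\xi_+\ne\xi_-$ gives $E_+\ne E_-$.

Thus the differential is onto. The smooth right inverse is given by the implicit
function theorem.
\end{proof}

\end{document}
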